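\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem~\ref{thm:main}}
\newtheorem*{corB}{Corollary~\ref{cor:trees}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\integers}{\mathbb Z}

\begin{document}

\title[Cubulated groups with unsolvable word problem]{Finitely presented cubulated groups\\ with unsolvable word problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely presented group $G$ with unsolvable word problem that acts freely on a locally finite, 3-dimensional CAT(0) cube complex. The complex is the universal cover of the Salvetti complex of a right-angled Artin group, and $G$ also acts freely and metrically properly on a product of three trees. Dimension three is optimal in both statements. The group is obtained from an infinite special cube complex by adding a single square, which turns one osculation of two hyperplanes into a crossing.
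\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
An action of a group $G$ on a CAT(0) cube complex $\widetilde X$ is \emph{metrically proper} if, for a point $x$ and each $r$, only finitely many elements of $G$ move $x$ a distance at most $r$. A group with such an action is \emph{cubulated}. In particular, $G$ is cubulated if it acts freely on a locally finite CAT(0) cube complex. The action is not required to be cocompact.

Several additional hypotheses allow one to solve the word problem in $G$. If the action is cocompact, then $G$ is biautomatic, by work of Niblo and Reeves~\cite{NR}. If $G$ is finitely generated and acts freely with special quotient, then it lies in a right-angled Artin group, by work of Haglund and Wise~\cite{HW}. If $G$ is finitely presented and acts freely on a 2-dimensional complex, then a tower argument reduces the problem to the cocompact case. Finite generation alone is not enough, since there are uncountably many finitely generated cubulated groups~\cite{AO,Leary}.

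This leaves the question of whether a \emph{finitely presented} cubulated group has solvable word problem. As far as we know, it has been open with or without restrictions on the dimension and degree of $\widetilde X$. In Section~\ref{sec:main}, we give a negative answer. For a finite graph $\Delta$, let $A(\Delta)$ be the associated right-angled Artin group, and let $\widetilde S(\Delta)$ be the universal cover of its Salvetti complex.

\begin{thmA}
There exist a finite 3-colorable graph $\Delta$ and a finitely presented group $G$ with unsolvable word problem such that $G$ acts freely on $\widetilde S(\Delta)$ by cubical automorphisms.
\end{thmA}

The complex $\widetilde S(\Delta)$ is locally finite and 3-dimensional, and $A(\Delta)$ is a cocompact lattice in its automorphism group. Thus a finitely presented discrete group of isometries of a proper, cocompact CAT(0) space can have unsolvable word problem. This cannot happen for a symmetric space, whose isometry group is linear. Grouping the hyperplanes by color, we obtain:

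\begin{corB}
There is a finitely presented group with unsolvable word problem that acts freely and metrically properly on a product of three trees.
\end{corB}

Properness is the difficulty here. Without it, such an action is easily obtained from Mihailova's subgroup of $F_2\times F_2$ (Remark~\ref{rem:improper}).

Section~\ref{sec:crossing} contains the geometric part of the proof. We begin with an infinite special cube complex in which two hyperplanes osculate at many 0-cubes, and we add a square at just one of these 0-cubes. This preserves nonpositive curvature and adds one relation to the fundamental group. A solution to the new word problem would tell us which paths lead to the distinguished 0-cube. Attaching squares to make osculating hyperplanes cross is also the basis of Hagen's recubulation~\cite[Section~2]{Hagen}. There it is done at every osculation of a simply connected complex, and no relation is imposed.

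The closest earlier results concern subgroups of cocompact groups. Baumslag, Bridson, Miller and Short combined the Rips construction~\cite{Rips} with fibre products to find finitely presented subgroups of CAT(0) groups with unsolvable conjugacy and membership problems~\cite{BBMS}. Bridson found such subgroups in right-angled Artin groups~\cite{Bridson}. All of these subgroups inherit a solution to the word problem. We use the same method to make the distinguished 0-cube unrecognizable, but we also need to control intersections with standard subgroups. This is done in Section~\ref{sec:rips}, with a variant of the nonpositively curved Rips constructions of Wise~\cite{Wise} and Haglund--Wise~\cite[Section~10]{HW}.

Section~\ref{sec:prelim} fixes notation and states the published results on which the proof depends.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cube complexes}
We refer to~\cite{BH,HW,Sageev} for background. A cube complex is \emph{nonpositively curved} if the link of each 0-cube is a flag simplicial complex, and it is \emph{CAT(0)} if it is also simply connected. All of our complexes are finite-dimensional.

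\begin{defn}[Local isometry]
A cubical map $Y\to Z$ is a \emph{local isometry} if it embeds the link of each 0-cube of $Y$ as a full subcomplex of the corresponding link in $Z$. A subcomplex is \emph{locally convex} if its inclusion is a local isometry.
\end{defn}

The following is standard; see~\cite[Proposition~II.4.14]{BH} and~\cite{HW}.

\begin{lem}\label{lem:convex}
Let $Y\to Z$ be a local isometry of connected cube complexes, with $Z$ nonpositively curved. Then $\pi_1Y\to\pi_1Z$ is injective, and a lift $\widetilde Y\to\widetilde Z$ is an embedding. Its image contains every geodesic of $\widetilde Z^{(1)}$ whose endpoints lie in the image.
\end{lem}

In particular, each component of the preimage in $\widetilde Z$ of a locally convex subcomplex of $Z$ is simply connected.

\begin{defn}[Crossing, osculation]
Consider distinct hyperplanes that are dual to 1-cubes $e,e'$ at a common 0-cube. They \emph{cross} there if $e,e'$ span a corner of a square, and otherwise they \emph{osculate} there. The \emph{crossing graph} of a cube complex has a vertex for each hyperplane and an edge for each pair of hyperplanes that cross somewhere.
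\end{defn}

In a CAT(0) cube complex $\widetilde X$, each hyperplane has two complementary components, and the distance in $\widetilde X^{(1)}$ between two 0-cubes is the number of hyperplanes separating them~\cite{Sageev}. A set $\mathcal W$ of pairwise non-crossing hyperplanes has a \emph{dual tree}, whose vertices are the components of $\widetilde X-\bigcup\mathcal W$ and whose edges are the elements of $\mathcal W$. The distance in this tree between the images of two 0-cubes is the number of elements of $\mathcal W$ separating them.

\subsection{Right-angled Artin groups}
Let $\Delta$ be a finite simplicial graph. The group $A(\Delta)$ is generated by the vertices of $\Delta$, subject to the relations that adjacent vertices commute. Its \emph{Salvetti complex} $S(\Delta)$ has one 0-cube, an oriented loop labeled by each vertex of $\Delta$, and a torus for each clique. It is nonpositively curved.

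A set $J$ of vertices generates a subgroup $A(J)$, which is the right-angled Artin group of the full subgraph on $J$. The corresponding subcomplex $S(J)$ is locally convex in $S(\Delta)$.

The next statement combines Agol's theorem~\cite[Theorem~1.1]{Agol} with two results of~\cite{HW}: covers of special cube complexes are special, and special cube complexes map to Salvetti complexes by local isometries.

\begin{thm}\label{thm:special}
Let $R$ be a compact connected nonpositively curved cube complex with word-hyperbolic fundamental group. Then $R$ has a connected finite cover $R_1$ with the following property. Every connected finite cover $R'$ of $R_1$ admits a local isometry to $S(\Lambda)$, where $\Lambda$ is the crossing graph of $R'$, sending each 1-cube to the loop labeled by its dual hyperplane.
\end{thm}

\subsection{Fibre products}
The \emph{fibre product} of epimorphisms $\phi_i:\Gamma_i\to Q$, for $i=1,2$, is the group
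\[\{(g_1,g_2)\in\Gamma_1\times\Gamma_2:\phi_1(g_1)=\phi_2(g_2)\}.\]
A group is of \emph{type $F_3$} if it has a classifying space with finite 3-skeleton.

\begin{thm}\label{thm:fibre}
Let $P$ be the fibre product of epimorphisms $\phi_i:\Gamma_i\to Q$.
\begin{enumerate}
\item If $\Gamma_1,\Gamma_2$ are finitely generated and $Q$ is finitely presented, then $P$ is finitely generated.
\item If $\Gamma_1,\Gamma_2$ are finitely presented, $\ker\phi_1$ is finitely generated, and $Q$ is of type $F_3$, then $P$ is finitely presented.
\end{enumerate}
\end{thm}

Statement (1) goes back to Mihailova~\cite{Mihailova}: the group $P$ is generated by lifts of the generators of $\Gamma_1$ and $\Gamma_2$, together with the pairs $(r,1)$, where $r$ runs over a finite set of normal generators of $\ker\phi_1$. Statement (2) is the asymmetric 1-2-3 theorem of Bridson, Howie, Miller and Short~\cite{BHMS}. We shall apply it to the groups given by the following theorem of Collins and Miller.

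\begin{thm}[\cite{CM}]\label{thm:CM}
There is a finite aspherical 2-complex whose fundamental group has unsolvable word problem.
\end{thm}

\section{Turning one osculation into a crossing}\label{sec:crossing}
Throughout this section, $\Delta_0$ is a finite graph, and $J,K$ are disjoint sets of vertices such that no edge joins $J$ to $K$.

\begin{defn}[The graph $\Delta$ and the group $G(H)$]\label{defn:G}
Form $\Delta$ from $\Delta_0$ by adding vertices $s_i,t_i$ for $i\in\integers/2$. Join each $s_i$ to every vertex of $J$, join each $t_i$ to every vertex of $K$, and add the two edges $s_0t_0$ and $s_1t_1$.

Given a subgroup $H\leq A(\Delta_0)$, let $H_J=H\cap A(J)$ and $H_K=H\cap A(K)$, and let
\[G(H)=\big\langle\,H,\,s,\,t\ \big|\ [s,H_J]=[t,H_K]=[s,t]=1\,\big\rangle.\]
\end{defn}

Since $J\cap K=\emptyset$, each clique of $\Delta$ lies in $\Delta_0$, in some $J\cup\{s_i\}$, in some $K\cup\{t_i\}$, or in some $\{s_i,t_i\}$. The main result of this section is:

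\begin{thm}\label{thm:crossing}
Let $H$ be any subgroup of $A(\Delta_0)$.
\begin{enumerate}
\item The group $G(H)$ acts freely on $\widetilde S(\Delta)$ by cubical automorphisms. The action preserves the labels of 1-cubes, except that it may change the subscripts of the labels $s_i,t_i$.
\item Let $j\in A(J)$ and $k\in A(K)$, and suppose that $g=jk$ lies in $H$. Then $[s,gtg^{-1}]=1$ in $G(H)$ if and only if $j\in H$.
\end{enumerate}
\end{thm}

We first build a complex $Z$ whose fundamental group contains $G(H)$, and then identify its universal cover.

\subsection{The complexes $Y$ and $Z$}
Let $Y_0$ be the cover of $S(\Delta_0)$ corresponding to $H$. Its 0-cubes are the cosets $Hg$, and a 1-cube labeled $v$ runs from $Hg$ to $Hgv$. The basepoint is $o=H$. Let $C_J,C_K\subset Y_0$ be the full preimages of $S(J),S(K)$. Each contains every 0-cube. Their components $C_J^o,C_K^o$ through $o$ have fundamental groups $H_J,H_K$.

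Define $f:Y_0^{(0)}\to\integers/2$ by $f(o)=0$ and $f(y)=1$ for $y\neq o$. Let $B_s$ be a wedge of two oriented loops labeled $s_0,s_1$, and let $B_t$ be a wedge of two oriented loops labeled $t_0,t_1$. We form $Z$ from $Y_0$ in two steps.
\begin{enumerate}
\item Attach $C_J\times B_s$ along $C_J$, and attach $C_K\times B_t$ along $C_K$. Each 0-cube $y$ now carries four new loops, denoted $s_i(y)$ and $t_i(y)$.
\item For each 0-cube $y$ and each $i\in\integers/2$, attach a square along the commutator of $s_i(y)$ and $t_{i+f(y)}(y)$.
\end{enumerate}
By the description of the cliques of $\Delta$, the link of $y$ in $Z$ is isomorphic to the link in $S(\Delta)$. The isomorphism adds $f(y)$ to the subscript of each $t_i$ and preserves all other labels. Hence $Z$ is nonpositively curved.

Let $Y\subset Z$ be the union of $Y_0$, the products $C_J^o\times s_0$ and $C_K^o\times t_0$, and the square attached along $[s_0(o),t_0(o)]$. It has one hyperplane labeled $s_0$ and one labeled $t_0$. They cross at $o$ and osculate at every other 0-cube of $C_J^o\cap C_K^o$.

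\begin{lem}\label{lem:Y}
The subcomplex $Y$ is locally convex in $Z$, and $\pi_1(Y,o)\cong G(H)$, with $s$ and $t$ represented by $s_0(o)$ and $t_0(o)$.
\end{lem}

\begin{proof}
Consider a corner at $y$ of a cube $c$ of $Z$, and suppose that all of the 1-cubes at this corner lie in $Y$. We must show that $c\subset Y$. If all of their labels are in $\Delta_0$, then $c\subset Y_0$. If $s_0$ occurs and $t_0$ does not, then $y\in C_J^o$, and $c$ is the product of $s_0$ with a cube of $C_J$ containing $y$. That cube lies in $C_J^o$, so $c\subset Y$. The case in which $t_0$ occurs without $s_0$ is the same. If both occur, then $c$ is a square from step (2) with $f(y)=0$. Thus $y=o$, and again $c\subset Y$.

By van Kampen's theorem, attaching $C_J^o\times s_0$ to $Y_0$ adds the generator $s$ and the relations $[s,H_J]=1$. Attaching $C_K^o\times t_0$ adds $t$ and the relations $[t,H_K]=1$. The remaining square adds $[s,t]=1$.
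\end{proof}

\subsection{The universal cover of $Z$}
The labels on $Z$ do not in general define a map to $S(\Delta)$, because of the shift by $f$. The next lemma removes this shift in the universal cover.

\begin{lem}\label{lem:relabel}
There is a cubical isomorphism $\widetilde Z\to\widetilde S(\Delta)$ that preserves the labels of 1-cubes, except possibly for the subscripts of $s_i,t_i$.
\end{lem}

\begin{proof}
Let $E\subset Z$ be the union of $C_J\times B_s$, $C_K\times B_t$, and all of the squares from step (2). Since no edge of $\Delta_0$ joins $J$ to $K$, the complex $E$ consists of exactly those cubes all of whose labels lie in $J\cup K\cup\{s_0,s_1,t_0,t_1\}$. Hence $E$ is locally convex. Its preimage $\widetilde E\subset\widetilde Z$ contains every 0-cube, and each component of $\widetilde E$ is simply connected, by Lemma~\ref{lem:convex}.

Define a $\integers/2$-valued 1-cochain $\omega$ on $E$ as follows. If a 1-cube $e$ has its label in $K$ and has endpoints $y,y'$, then $\omega(e)=f(y)+f(y')$. Otherwise $\omega(e)=0$. The sum of $\omega$ around a square of $C_K$ vanishes, because each corner contributes twice. A square $e\times t_i$ has the sum $2\omega(e)=0$. No other square of $E$ has a label in $K$. Thus $\omega$ is a cocycle.

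Pull $f$ and $\omega$ back to $\widetilde E$. There is then a function $\epsilon:\widetilde Z^{(0)}\to\integers/2$ with $\epsilon(x)+\epsilon(x')=\omega(e)$ for each 1-cube $e$ of $\widetilde E$ with endpoints $x,x'$. Let $\epsilon'=\epsilon+f$. The 1-cubes labeled $s_i$ or $t_i$ project to loops, so $f$ is constant along them. It follows that:
\begin{itemize}
\item $\epsilon$ is constant along each 1-cube labeled $s_i$, $t_i$, or by an element of $J$;
\item $\epsilon'$ is constant along each 1-cube labeled $s_i$, $t_i$, or by an element of $K$.
\end{itemize}

We now relabel $\widetilde Z$, keeping all orientations. A 1-cube labeled $s_i$ at $x$ receives the label $s_{i+\epsilon(x)}$, and a 1-cube labeled $t_i$ at $x$ receives the label $t_{i+\epsilon'(x)}$. By the two properties above, this does not depend on the choice of the endpoint $x$, and opposite sides of each square receive the same label. A square at $x$ with old labels $s_i$ and $t_{i+f(x)}$ has new labels $s_{i+\epsilon(x)}$ and $t_{i+\epsilon(x)}$, which are adjacent in $\Delta$.

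The new labels therefore define a cubical map $\widetilde Z\to S(\Delta)$. It is an isomorphism on each link, and hence a covering map. Since $\widetilde Z$ is simply connected, it lifts to the required isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crossing}]
By Lemmas~\ref{lem:Y} and~\ref{lem:convex}, $G(H)$ is a subgroup of $\pi_1Z$. It thus acts freely on $\widetilde Z$, preserving the original labels. Statement (1) now follows from Lemma~\ref{lem:relabel}.

To prove (2), let $y=Hj$. A word in $J^{\pm1}$ representing $j$ determines a path $\alpha$ from $o$ to $y$ in $C_J^o$. Since $jk\in H$, a word in $K^{\pm1}$ representing $k$ determines a path $\beta$ from $y$ to $o$ in $C_K^o$. The loop $\alpha\beta$ represents $g$. The cylinders $\alpha\times s_0$ and $\beta\times t_0$ map to $Y$, and they show that $s$ and $t$ are represented by $\alpha\,s_0(y)\,\alpha^{-1}$ and $\beta^{-1}t_0(y)\,\beta$. Hence $[s,gtg^{-1}]$ is represented by
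\[\alpha\,[s_0(y),t_0(y)]\,\alpha^{-1}.\]

If $j\in H$, then $y=o$, and the commutator bounds a square of $Y$. If $j\notin H$, then $f(y)=1$, so no square of $Z$ has a corner spanned by $s_0(y)$ and $t_0(y)$. The wedge of these two loops is then locally convex, and their commutator is essential by Lemma~\ref{lem:convex}.
\end{proof}

\section{A bipartite Rips construction}\label{sec:rips}
For $G(H)$ to be finitely presented, it suffices that $H$ be finitely presented and that $H_J$ and $H_K$ be finitely generated. The following proposition will allow us to arrange all three conditions at once.

\begin{prop}\label{prop:rips}
Let $Q$ be a finitely presented group. Then there exist a finite-index subgroup $Q'\leq Q$, a finite bipartite graph $\Lambda$ with parts $U,V$, a finitely presented subgroup $\Gamma\leq A(\Lambda)$, and an epimorphism $\phi:\Gamma\to Q'$ such that:
\begin{enumerate}
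\item $\ker\phi$ is finitely generated;
\item the groups $\Gamma_U=\Gamma\cap A(U)$ and $\Gamma_V=\Gamma\cap A(V)$ are finitely generated, and $\phi$ maps each of them onto $Q'$.
\end{enumerate}
\end{prop}

A square complex is a \emph{VH-complex} if its 1-cubes are divided into \emph{horizontal} and \emph{vertical} ones, and the two types alternate around each square. We deduce the proposition from the following lemma, whose proof is given afterwards.

\begin{lem}\label{lem:R}
Let $Q$ be a finitely presented group. There exist a compact connected based nonpositively curved VH-complex $R$, with $\pi_1R$ word-hyperbolic, and an epimorphism $\phi:\pi_1R\to Q$ with finitely generated kernel. Moreover, the subgroups $\Pi_h,\Pi_v\leq\pi_1R$ represented by horizontal and by vertical based loops both map onto $Q$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:rips}]
Let $R_1\to R$ be the cover provided by Theorem~\ref{thm:special}, and let $\Gamma_1=\pi_1R_1$. Let
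\[Q'=\phi(\Pi_h\cap\Gamma_1)\cap\phi(\Pi_v\cap\Gamma_1),\qquad\Gamma=\Gamma_1\cap\phi^{-1}(Q').\]
These subgroups have finite index in $Q$ and $\pi_1R$. Both $\Pi_h\cap\Gamma$ and $\Pi_v\cap\Gamma$ map onto $Q'$. The kernel of $\phi|_\Gamma$ has finite index in $\ker\phi$, so it is finitely generated.

Let $R'$ be the cover corresponding to $\Gamma$, and let $\Lambda$ be its crossing graph. Let $U$ be the set of hyperplanes dual to horizontal 1-cubes, and let $V$ be the set of those dual to vertical 1-cubes. This is a bipartition of $\Lambda$. By Theorem~\ref{thm:special} and Lemma~\ref{lem:convex}, we may regard $\Gamma$ as a subgroup of $A(\Lambda)$, and $\widetilde R$ as a subcomplex of $\widetilde S(\Lambda)$ containing the 0-cubes in $\Gamma$.

If $g\in\Gamma\cap A(U)$, then some geodesic from $1$ to $g$ has all of its labels in $U$. This geodesic lies in $\widetilde R$, by Lemma~\ref{lem:convex}, and projects to a horizontal loop. Conversely, every horizontal based loop in $R'$ represents an element of $A(U)$. Hence $\Gamma_U=\Pi_h\cap\Gamma$. This group maps onto $Q'$, and it is finitely generated because it is carried by a finite graph in $R'$. The same argument applies to $\Gamma_V$.
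\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:R}]
Write $Q=\langle x_1,\ldots,x_m\mid r_1,\ldots,r_\ell\rangle$, where the $r_i$ are nonempty reduced words. Choose $n$ with $n^2\geq16mn+m+\ell$. Let $\Omega$ be a wedge of horizontal loops $x_1,\ldots,x_m,a_1,\ldots,a_{2n}$ and vertical loops $y_1,\ldots,y_m,b_1,\ldots,b_{2n}$.

\medskip
\textbf{The relators:} A \emph{block} is a quadruple $(a,a',b,b')=(a_{2p-1},a_{2p},b_{2q-1},b_{2q})$, with $1\leq p,q\leq n$. We attach $16mn+m+\ell$ discs to $\Omega$, using a different block for each. In each word below, $(a,a',b,b')$ is the block assigned to that disc. The indices range over all allowed values.
\begin{enumerate}
\item[(I)] Let $(w,w')$ be one of the pairs
\[(r_i,1),\qquad(x_i,y_i^{-1}),\qquad(x_i^{\pm1}a_jx_i^{\mp1},1),\qquad(1,y_i^{\pm1}b_jy_i^{\mp1}),\]
where $1$ is the empty word. With $d=|w|+2$ and $e=|w'|+2$, attach a disc along
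\[(awa)\,(bw'b)\,a^{-d}\,b^{-e}\,(a')^{d}\,b^{e}\,(a')^{-d}\,b^{-e}.\]
\item[(II)] For $z=x_i^{\pm1}$ and $c=b_j$, attach a disc along
\[(az)\,c\,(z^{-1}a^{-1})\,b^{-1}\,(a')^{2}\,b\,(a')^{-2}\,b^{-1}.\]
\item[(III)] For $z=y_i^{\pm1}$ and $c=a_j$, attach a disc along
\[(bz)\,c\,(z^{-1}b^{-1})\,a^{-1}\,(b')^{2}\,a\,(b')^{-2}\,a^{-1}.\]
\end{enumerate}

Let $R$ be the resulting complex, and let $N\leq\pi_1R$ be generated by the $a_j$ and $b_j$. The last two families in (I), together with (II) and (III), show that conjugating a generator of $N$ by $x_i^{\pm1}$ or $y_i^{\pm1}$ gives an element of $N$. Hence $N$ is normal. Modulo $N$, the relations reduce to $r_i=1$ and $x_i=y_i$. Thus $\pi_1R/N\cong Q$, and both the $x_i$ and the $y_i$ map to generating sets.

\medskip
\textbf{Nonpositive curvature:} Each disc is an octagon whose sides are reduced words, alternately horizontal and vertical. Its four horizontal sides have a common length $d$, and its four vertical sides have a common length $e$. Subdivide each loop of $\Omega$ into two 1-cubes. Join the center of each octagon to the midpoints of its sides, and make each of the eight resulting quadrilaterals a $d\times e$ grid of squares. This makes $R$ a VH-complex, so all links are bipartite graphs. It remains to check that they have no multiple edges.

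The link of the center of an octagon is an 8-cycle, and the link of any other interior 0-cube is a 4-cycle. Suppose that the boundary of an octagon passes through a 0-cube of $\Omega$ at an interior point of a side. This contributes a path of length 2 to the link. Its middle vertex lies on no other edge, and its endpoints are distinct because the side is reduced.

The remaining edges come from corners of octagons, and lie in the link of the basepoint. Name each direction in $\Omega$ at the basepoint by the letter read on leaving in that direction. A corner between consecutive letters $u,v$ then gives the edge $\{u^{-1},v\}$. A disc of type (I) gives each of the eight edges
\[\{a^{\pm1},b^{\pm1}\},\qquad\{(a')^{\pm1},b^{\pm1}\}\]
once. A disc of type (II) gives each of the eight edges
\[\{z^{-1},c^{\pm1}\},\qquad\{a,b^{\pm1}\},\qquad\{(a')^{\pm1},b^{\pm1}\}\]
once, and type (III) is symmetric. An edge $\{z^{-1},c^{\pm1}\}$ determines the pair $(z,c)$, and every other edge determines a block. Hence no edge arises from two different discs, and $R$ is nonpositively curved.

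\medskip
\textbf{Hyperbolicity:} Give $\widetilde R$ its CAT(0) metric. An isometrically embedded Euclidean plane in $\widetilde R$ would be a union of squares, with each of its 1-cubes lying in two of those squares. Each 1-cube interior to an octagon lies in exactly two squares of $\widetilde R$. A plane containing one square of an octagon would therefore contain them all, and so would have a point of total angle $4\pi$. This is impossible. By the flat plane theorem~\cite[Theorem~III.H.1.5]{BH}, a proper cocompact CAT(0) space with no such plane is hyperbolic, so $\pi_1R$ is word-hyperbolic.
\end{proof}

\section{Cubulated groups with unsolvable word problem}\label{sec:main}

\subsection{Free actions on $\widetilde S(\Delta)$}

\begin{thm}\label{thm:main}
There exist a finite 3-colorable graph $\Delta$ and a finitely presented group $G$ with unsolvable word problem such that $G$ acts freely on $\widetilde S(\Delta)$ by cubical automorphisms.
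\end{thm}

\begin{proof}
Let $Q$ be the group from Theorem~\ref{thm:CM}, and apply Proposition~\ref{prop:rips} to obtain $Q',\Lambda,U,V,\Gamma$ and $\phi$. Since $Q'$ has finite index in $Q$, it is of type $F_3$ and has unsolvable word problem.

\medskip
\textbf{A fibre product:} Let $V^*$ be a disjoint copy of $V$, and write $\gamma\mapsto\gamma^*$ for the induced isomorphism of free groups $A(V)\to A(V^*)$. Let $W$ be a set in bijection with a finite generating set of $Q'$. Let $\Theta$ be the join of $\Lambda$ with the edgeless graph on $V^*\sqcup W$, so that
\[A(\Theta)=A(\Lambda)\times\big(A(V^*)*A(W)\big).\]
The subgroup $\Phi=\Gamma_V^**A(W)$ of the second factor is free of finite rank. Define an epimorphism $\psi:\Phi\to Q'$ by sending $\gamma^*$ to $\phi(\gamma)$ for $\gamma\in\Gamma_V$, and sending $W$ to the chosen generators. Let $P\leq\Gamma\times\Phi\leq A(\Theta)$ be the fibre product of $\phi$ and $\psi$. By Theorem~\ref{thm:fibre}.(2), $P$ is finitely presented.

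Let
\[M=P\cap A(U\cup W),\qquad L=P\cap A(V\cup V^*).\]
Then $M$ is the fibre product of $\Gamma_U\to Q'$ and $A(W)\to Q'$. Since $\Phi\cap A(V^*)=\Gamma_V^*$, the group $L$ is the fibre product of $\Gamma_V\to Q'$ and $\Gamma_V^*\to Q'$. Both are finitely generated, by Proposition~\ref{prop:rips}.(2) and Theorem~\ref{thm:fibre}.(1). The set $V\cup V^*$ spans a complete bipartite graph, and $L$ is invariant under the automorphism that exchanges each $v$ with $v^*$.

\medskip
\textbf{The subgroup $H$:} Let $\overline\Theta$ be a second copy of $\Theta$, and use bars for the corresponding vertices, elements and subgroups. Form $\Delta_0$ from $\Theta\sqcup\overline\Theta$ by gluing the two complete bipartite graphs, identifying $\overline v$ with $v^*$ and $\overline{v^*}$ with $v$ for each $v\in V$. Then
\[A(\Delta_0)=A(\Theta)*_{A(V\cup V^*)}A(\overline\Theta).\]
By the symmetry of $L$, both $P$ and $\overline P$ meet the amalgamated subgroup in $L$. A reduced word in $P*_L\overline P$ is therefore reduced in $A(\Delta_0)$. Hence $H=\langle P,\overline P\rangle$ satisfies
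\[H\cong P*_L\overline P,\qquad H\cap A(\Theta)=P,\qquad H\cap A(\overline\Theta)=\overline P.\]
In particular, $H$ is finitely presented.

\medskip
\textbf{The group $G$:} Let $J=U\cup W$ and $K=\overline U\cup\overline W$. Neither set meets $\Theta\cap\overline\Theta$, so they are disjoint and no edge of $\Delta_0$ joins them. Let $\Delta$ and $G=G(H)$ be as in Definition~\ref{defn:G}. The groups $H_J=M$ and $H_K=\overline M$ are finitely generated, so $G$ is finitely presented. It acts freely on $\widetilde S(\Delta)$ by Theorem~\ref{thm:crossing}.(1).

The vertices of $\Delta$ are partitioned by the three sets
\begin{equation}\label{eq:colors}
U\cup\overline U,\qquad V\cup\overline W\cup\{s_0,s_1\},\qquad V^*\cup W\cup\{t_0,t_1\}.
\end{equation}
Each edge of $\Theta$ joins two different sets among $U$, $V$, $V^*\cup W$. Each edge of $\overline\Theta$ joins two different sets among $\overline U$, $V^*$, $V\cup\overline W$. The neighbors of $s_i$ lie in $U\cup W\cup\{t_i\}$, and those of $t_i$ lie in $\overline U\cup\overline W\cup\{s_i\}$. Thus~\eqref{eq:colors} is a 3-coloring of $\Delta$.

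\medskip
\textbf{The word problem:} Let $w$ be a word in $W^{\pm1}$, and let $g_w=w\overline w$. We claim that $g_w\in H$. Choose $\gamma\in\Gamma_V$ with $\phi(\gamma)=\psi(w)$, and write
\[g_w=\big(w(\gamma^*)^{-1}\big)\,\big(\gamma^*\gamma\big)\,\big(\gamma^{-1}\overline w\big).\]
The first factor lies in $\ker\psi\leq P$, and the second lies in $L$. The third is the barred copy of $(\gamma^*)^{-1}w\in\ker\psi$, so it lies in $\overline P$. This proves the claim.

Since $w\in A(J)$ and $\overline w\in A(K)$, Theorem~\ref{thm:crossing}.(2) shows that $[s,g_wtg_w^{-1}]=1$ exactly when $w\in H$. As $H\cap A(\Theta)=P$, we conclude that
\begin{equation}\label{eq:reduction}
[s,g_wtg_w^{-1}]=1\ \text{ in }G\quad\Longleftrightarrow\quad\psi(w)=1\ \text{ in }Q'.
\end{equation}

Fix a finite generating set of $H$. Given $w$, enumerate the words in these generators, together with the consequences of the relations of $A(\Delta_0)$, until a word equal to $g_w$ is found. This search terminates because $g_w\in H$. We can thus compute, from $w$, a word in the generators of $G$ that represents $[s,g_wtg_w^{-1}]$. By~\eqref{eq:reduction}, a solution to the word problem in $G$ would give one in $Q'$, a contradiction.
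\end{proof}

\begin{cor}\label{cor:properties}
The group $G$ embeds coarsely in $A(\Delta)$. However, $G$ is not a subgroup of any group that acts properly and cocompactly on a CAT(0) space, and its Dehn function has no recursive upper bound.
\end{cor}

\begin{proof}
An orbit map for a metrically proper action of a finitely generated group is a coarse embedding, and the 1-skeleton of $\widetilde S(\Delta)$ is a Cayley graph of $A(\Delta)$. A recursive bound on the Dehn function of $G$ would solve its word problem. So would an embedding in a CAT(0) group, since such a group satisfies a quadratic isoperimetric inequality~\cite[Chapter~III.$\Gamma$.1]{BH}.
\end{proof}

\subsection{Products of trees}

\begin{cor}\label{cor:trees}
There is a finitely presented group with unsolvable word problem that acts freely and metrically properly on a product of three trees.
\end{cor}

\begin{proof}
Let $G$ and $\Delta$ be as above. Color each hyperplane of $\widetilde S(\Delta)$ by the class in~\eqref{eq:colors} containing its label. Hyperplanes of the same color do not cross. The vertices $s_0,s_1$ have the same color, as do $t_0,t_1$, so $G$ preserves the coloring by Theorem~\ref{thm:crossing}.(1). Hence $G$ acts on the three dual trees $T_1,T_2,T_3$.

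The induced equivariant map from the 0-skeleton of $\widetilde S(\Delta)$ to $T_1\times T_2\times T_3$ is isometric for the $\ell^1$ metric, since both distances count separating hyperplanes. The action on $\widetilde S(\Delta)$ is metrically proper, and so the action on the product is too. In particular, its point stabilizers are finite. Finally, $G$ is torsion-free, because it acts freely on a complete CAT(0) space. The action on the product is therefore free.
\end{proof}

\begin{rem}[Free actions that are not proper]\label{rem:improper}
Let $M\leq F_2\times F_2$ be a finitely generated subgroup with unsolvable membership problem~\cite{Mihailova}. The finitely presented group $\langle F_2\times F_2,s\mid[s,M]=1\rangle$ has unsolvable word problem. It acts on two trees through its retraction to $F_2\times F_2$, and it acts freely on the product of these with its Bass--Serre tree. This action is not metrically proper: the infinitely many elements $[h,s]$, with $h\in F_2\times F_2$, all move the basepoint a distance at most 2.
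\end{rem}

\begin{rem}[Dimension two]\label{rem:two}
The number three cannot be lowered in Theorem~\ref{thm:main} or Corollary~\ref{cor:trees}. This follows from the tower argument in the proof of~\cite[Theorem~II.5.27]{BH}. Let a finitely presented group $G$ act freely on a CAT(0) square complex $\widetilde X$. That argument produces a finite complex $D$ and a map $D\to G\backslash\widetilde X$ which induces an isomorphism of fundamental groups and is a composition of coverings and inclusions of subcomplexes. The links of $D$ are subgraphs of links of $\widetilde X$, so $D$ is nonpositively curved. Hence $G$ has solvable word problem, by~\cite{NR}.
\end{rem}

Our construction does not make the trees in Corollary~\ref{cor:trees} locally finite. We do not know whether a finitely presented group acting properly on a finite product of locally finite trees must have solvable word problem.

\begin{thebibliography}{BHMS13}

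\bibitem[Ago13]{Agol}
I.~Agol, \emph{The virtual Haken conjecture} (with an appendix by I.~Agol, D.~Groves and J.~Manning), Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem[AO15]{AO}
G.~Arzhantseva and D.~Osajda, \emph{Infinitely presented small cancellation groups have the Haagerup property}, J. Topol. Anal. \textbf{7} (2015), 389--406.

\bibitem[BBMS00]{BBMS}
G.~Baumslag, M.~R. Bridson, C.~F. Miller~III and H.~Short, \emph{Fibre products, non-positive curvature, and decision problems}, Comment. Math. Helv. \textbf{75} (2000), 457--477.

\bibitem[BH99]{BH}
M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BHMS13]{BHMS}
M.~R. Bridson, J.~Howie, C.~F. Miller~III and H.~Short, \emph{On the finite presentation of subdirect products and the nature of residually free groups}, Amer. J. Math. \textbf{135} (2013), 891--933.

\bibitem[Bri13]{Bridson}
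M.~R. Bridson, \emph{On the subgroups of right-angled Artin groups and mapping class groups}, Math. Res. Lett. \textbf{20} (2013), 203--212.

\bibitem[CM99]{CM}
D.~J. Collins and C.~F. Miller~III, \emph{The word problem in groups of cohomological dimension 2}, Groups St Andrews 1997 in Bath, I, London Math. Soc. Lecture Note Ser. 260, Cambridge Univ. Press, 1999, 211--218.

\bibitem[Hag14]{Hagen}
M.~F. Hagen, \emph{Weak hyperbolicity of cube complexes and quasi-arboreal groups}, J. Topol. \textbf{7} (2014), 385--418.

\bibitem[HW08]{HW}
F.~Haglund and D.~T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem[Lea18]{Leary}
I.~J. Leary, \emph{Uncountably many groups of type FP}, Proc. London Math. Soc. \textbf{117} (2018), 246--276.

\bibitem[Mih58]{Mihailova}
K.~A. Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR \textbf{119} (1958), 1103--1105.

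\bibitem[NR98]{NR}
G.~A. Niblo and L.~D. Reeves, \emph{The geometry of cube complexes and the complexity of their fundamental groups}, Topology \textbf{37} (1998), 621--633.

\bibitem[Rip82]{Rips}
E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. \textbf{14} (1982), 45--47.

\bibitem[Sag95]{Sageev}
M.~Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. \textbf{71} (1995), 585--617.

\bibitem[Wis98]{Wise}
D.~T. Wise, \emph{Incoherent negatively curved groups}, Proc. Amer. Math. Soc. \textbf{126} (1998), 957--964.

\end{thebibliography}

\end{document}
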